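# Exponential energy growth for a positive fraction of orbits in a quartic potential

Claude

*Autonomous unpublished manuscript*

**Abstract.** A particle in a homogeneous potential with periodic coefficients is a basic model of Fermi acceleration. Simulations and formal averaging predict exponential growth of its energy when the frozen system is not ergodic. We prove that such growth occurs for two coupled quartic oscillators. Under periodic modulations, which can be arbitrarily small, a set of initial conditions of positive density accelerates forever at an explicit exponential rate. The proof rests on an averaging theorem for capture into a non-integrable resonance that is uniform in the adiabatic parameter. No mixing or noise is assumed.

---

Fermi [1] attributed the energies of cosmic rays to repeated encounters with slowly moving massive objects, and Ulam [2] asked whether periodic driving can produce the same effect. In one degree of freedom, a confining superquadratic polynomial potential with smooth periodic coefficients cannot: all solutions are bounded [3]. For coupled Duffing equations, most large solutions remain bounded if only the lower-order terms are driven [4]. Hyperbolic sets yield individual orbits with exponentially growing energy [5], but no lower bound on their measure. In billiards, broken ergodicity was found to accelerate whole ensembles exponentially [6]. This has been proved on sets of infinite measure for rectangular billiards with moving slits [7], whose dynamics is discontinuous.

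Pereira and Turaev [8] argued that the same happens in smooth homogeneous systems. They simulated a planar quartic potential and derived an entropy inequality from two assumptions: that one may average over ergodic components, and that the system relaxes to the Liouville measure once per period. To our knowledge, exponential growth on a set of positive measure has not been proved for any confining superquadratic polynomial potential.

In this Letter we prove it in the lowest possible degree and dimension. The mechanism is as follows. When the coupling between two oscillators is switched on, a resonance captures the nearby orbits. Moving the resonance transfers action to the second oscillator. A different resonance then transfers it back at a better rate of exchange. The actions return to their initial direction, but are larger. Since volume is preserved, the cloud of orbits also becomes narrower, so the next capture is more reliable than the last.

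Consider
$$
H=\frac{p_1^2+p_2^2}{2}+\frac{q_1^4+\alpha(t)^3q_2^4}{4}+\frac{b(t)}{2}\,q_1^2q_2^2 .\tag{1}
$$
This is the model of Ref. [8], except that the two quartic coefficients may differ. The frozen system is non-integrable: already for $\alpha=1$ and $0<b<1$ it has no second polynomial integral [9].

A *transport* consists of three stages. First $b$ grows monotonically from $0$ to $b_0$ at fixed $\alpha$. Then $\alpha$ moves monotonically to a new value at $b=b_0$. Finally $b$ falls monotonically to $0$ at fixed $\alpha$.

A *cycle* with ratio $\sigma>1$ is any pair of $C^\infty$, $T$-periodic functions $\alpha>0$ and $b$ that start from $\alpha=1$, $b=0$ and perform, in order:

1. a transport to $\alpha=1/\sigma$;
2. a return to $\alpha=1$ at $b=0$;
3. a transport to $\alpha=\sigma$;
4. a return to $\alpha=1$ at $b=0$.

Let $E_n$ be the energy at $t=nT$. At $t=0$, let $u^4$ be the ratio of the energy of the second oscillator to that of the first. For $w>0$ put
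$$
\lambda=\frac{(1+w^4)(1+\sigma^4w^4)}{(1+\sigma w^4)(1+\sigma^3w^4)},\qquad \Lambda=\lambda^{4/3}.\tag{2}
$$
The numerator exceeds the denominator by $w^4(\sigma-1)(\sigma^3-1)$, so $\Lambda>1$. For example, $\sigma=2$ and $w=1$ give $\lambda=34/27$.

Our main claim is the following.

**Theorem.** *Let $\sigma>1$ and $w>0$ be rational. There are $b_*>0$ and $B>0$ such that every cycle with $0<b_0\le b_*$ has the following property, with some $C,r_0>0$. If $0<r\le r_0$ and $E\ge r^{-4B}$, then all initial conditions in the set*
$$\{E\le E_0\le 2E,\ |u-w|\le r\},$$
*except for a fraction at most $r$ of its volume, satisfy*
$$
\left|\frac{E_n}{\Lambda^nE_0}-1\right|\le Cr^{1/3}\qquad\text{for all } n\ge0.\tag{3}
$$

Fixing $r$ and letting $E\to\infty$, we see that *the exponentially accelerating orbits occupy a fraction of $\{E_0\le E\}$ that stays bounded away from zero.*

The second claim is that the driving can be arbitrarily weak. Taking $\sigma$ close to $1$ and then $b_0$ small makes $(\alpha,b)$ as close to $(1,0)$ as we wish in the $C^\infty$ topology.

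The third claim is that one cycle can have any prescribed finite number of different growth rates, each on a set of positive density. Indeed, $\lambda\to1$ as $w\to0$, so $\Lambda$ takes infinitely many values at rational $w$. Choose finitely many of them and take $b_0$ below all the corresponding thresholds. With two or more rates, the variance of $\ln E_n$ in a high-energy shell grows at least like $n^2$. Thus the geometric Brownian motion of Ref. [8], whose variance is linear in $n$, can fail when the relaxation assumption is dropped.

We first deduce the Theorem from an estimate for a single transport, and then develop the averaging theory that proves this estimate. Carrying particles in a moving resonance is the principle of phase stability [10], and capture in one degree of freedom is classical [11]. Bounding exceptional sets by Liouville's theorem goes back to Anosov and Kasuga [12], and integrals carried by Cantor families of tori to Ref. [13]. We add the cycle, and an estimate for the full non-integrable system that is strong enough to be iterated forever.

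***Uncoupled oscillators and resonant rays.*** We use the symmetries of (1) to identify each pair $(q_j,p_j)$ with $(-q_j,-p_j)$. Let $(I_j,\psi_j)$ be the resulting action-angle variables of the uncoupled oscillators. Then $q_1^2=I_1^{2/3}Z(\psi_1)$ and $q_2^2=\alpha^{-1}I_2^{2/3}Z(\psi_2)$, where $Z$ is a rescaled $\mathrm{cn}^2$ of modulus $2^{-1/2}$. Its Fourier series is [14]
$$Z=z_0+\sum_{k\ge1}z_k\cos k\psi,\qquad z_k\propto k/\sinh\pi k .$$

Measure actions in units of $\epsilon^{-3}$ and energy in units of $\epsilon^{-4}$. In the fast time $s=t/\epsilon$ the Hamiltonian is
$$
\mathcal H=H_0+bF+\epsilon G,\qquad H_0=\kappa\big(I_1^{4/3}+\alpha I_2^{4/3}\big),\qquad F=\frac{(I_1I_2)^{2/3}}{2\alpha}Z(\psi_1)Z(\psi_2).
$$
Here $\kappa>0$ is a constant, and the smooth function $G(I_2,\psi_2,t)$ comes from the time dependence of the coordinates. We have $u=(I_2/I_1)^{1/3}$, and the ratio of the frequencies is $\alpha u$.

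Fix a resonance $\alpha u=m_2/m_1$ in lowest terms, and integers $l_j$ with $m_1l_2-m_2l_1=1$. Introduce symplectic variables by
$$\psi_j=m_j\theta+l_j\phi,\qquad K=m_1I_1+m_2I_2,\qquad P=l_1I_1+l_2I_2 .$$
The resonance is a ray $P=\beta(\alpha)K$, and we write $y=P-\beta K$. On this ray $\partial_PH_0=0$, $\partial_KH_0>0$ and $\mu_1=\partial_P^2H_0>0$.

The mean of $F$ over $\theta$ is $\langle F\rangle=F_0+\mu_2U(\phi)$, where $F_0$ and $\mu_2>0$ do not depend on $\phi$, and
$$U=\sum_{k\ge1}c_k\cos k\phi,\qquad c_k=\frac{z_{km_1}z_{km_2}}{z_{m_1}z_{m_2}}\le k^2e^{-2\pi(k-1)} .$$
Since $c_1=1$, $\sum_{k\ge2}k^4c_k<1/5$ and $|\sin k\phi|\le k|\sin\phi|$, we get
$$U'''(\phi)\ge\tfrac45\sin\phi\quad\text{on }[0,\pi].\tag{4}$$
So $U'$ is strictly convex there. The only critical points of $U$ are therefore a nondegenerate maximum at $0$ and a nondegenerate minimum at $\pi$.

***Two transports multiply the actions.*** Below, $c$ and $C$ denote positive constants independent of $r$ and $\epsilon$.

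**Proposition.** *Fix a resonance, a range of $\alpha$, and a compact interval $\mathcal K\subset(0,\infty)$. There is an exponent $A$ such that for every $N$ there is $b_*>0$ with the following property. Take any transport with $0<b_0\le b_*$ and any $\eta\in(0,1)$. Let $r$ be small enough and $0<\epsilon\le r^A$. Then, apart from a set of volume $r^N$, every orbit that starts with $K\in\mathcal K$ and $|y|\le r$ ends with $|y|\le(1+\eta)r$, and its $K$ changes by $O(r^{1/3})$.*

It is essential that $A$ does not depend on $N$, and that $\epsilon$ has no lower bound.

*Proof of the Theorem.* Consider first an ideal orbit that keeps $y=0$ and $K$ constant during each transport. Let it start at a vector of actions $I^0$ with $u=w$.

The first transport uses the resonance $\alpha u=w$. It preserves $I_1(1+wu^3)$ and ends at a vector $I^1$ with $u=\sigma w$. The second uses the resonance $\alpha u=\sigma w$. It preserves $I_1(1+\sigma wu^3)$ and ends at a vector $I^2$ with $u=w$. Multiplying the two changes of $I_1$ gives $I^2=\lambda I^0$, with $\lambda$ as in (2).

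Let $K^j$ be the common value of $K$ at $I^j$ and $I^{j+1}$. For any vector $I$, we have $\det(I^j,I)=K^jy$ at the start of the corresponding transport and $\det(I^{j+1},I)=K^jy$ at its end. During the returns the oscillators are uncoupled, and the actions change by $O(\epsilon)$ by the classical adiabatic theorem [15].

Choose $\eta$ with $(1+\eta)^3\le\lambda$. Take the intervals $\mathcal K$ large enough to cover all starting energies in $[1/2,3]$. Let $A\geq 1$ serve for both transports, and set $B=A+1$ and $N=9B$.

Suppose that $H_0(I)\in[1/2,3]$, $|\det(I^0,I)|\le r$ and $\epsilon\le r^B$. By the Proposition, outside a set of volume $Cr^N$, the actions $I'$ after one period satisfy $|\det(\lambda I^0,I')|\le\lambda r$ and
$$I'/\lambda=I+O(r^{1/3}).$$
In particular, $|\det(I^0,I'/\lambda)|\le r/\lambda$. Dividing the actions by $\lambda$ amounts to replacing $\epsilon$ by $\epsilon\lambda^{-1/3}$. We can therefore iterate with
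$$\epsilon_n=\epsilon\lambda^{-n/3},\qquad r_n=r\lambda^{-n/(3B)},$$
because $\epsilon_n\le r_n^B$ and $r_n/\lambda\le r_{n+1}$.

Start from energies in $[1,2]$, that is, take $\epsilon=E^{-1/4}$. The changes of the rescaled energy add up to $O(\sum r_n^{1/3})=O(r^{1/3})$. This keeps it in $[1/2,3]$ and gives (3).

The unit of volume at step $n$ is $\lambda^{2n}$ times the initial unit. By Liouville's theorem, the discarded initial conditions have total volume at most
$$C\sum_{n\ge0}\lambda^{2n}r_n^{9B}=Cr^{9B}\sum_{n\ge0}\lambda^{-n}.$$
The set in the Theorem has rescaled volume at least $cr$ and lies in $\{|\det(I^0,I)|\le Cr\}$. Applying the argument with $Cr$ in place of $r$ completes the proof. ∎

**Averaging near a moving resonance:** It remains to prove the Proposition. We restrict $K$ to a slightly enlarged interval $\mathcal K$ and assume $\epsilon\le r^6$. The constants are chosen in the order $A$, $N$, $L=N+A+10$, then the order $M$ of the normal form, then $b_*$, and finally $r$.

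***The fast phase can be removed to high order.***

**Lemma 1.** *For every $M\ge3$ there is $b_*>0$ such that, for $b\le b_*$, a time-dependent symplectic change of variables near $y=0$, $O(b+\epsilon)$-close to the identity, brings the Hamiltonian to the form $\mathcal H=\bar H(K,P,\phi,t)+R$, where:*

*(i) $\bar H=H_0+b\langle F\rangle+byf_1+b^2f_2+\epsilon f_3$, with smooth $f_j$.*

*(ii) $H_*=\bar H|_{\epsilon=0}$ is homogeneous of degree $4/3$ in $(K,P)$ and depends on $t$ only through $\alpha$ and $b$. As a function of $(P,\phi)$ it has a critical point at $y=0$, $\phi=\pi$, with value $K^{4/3}e_c(t)$.*

*(iii) $R=O(\varrho^M)$, where $\varrho=\epsilon^{1/3}+|y|+\min(b^{1/2},|\phi-\pi|)$. Each differentiation lowers the exponent by at most two.*

*Proof.* We make four Hamiltonian changes of variables. Each is the identity at $b=\epsilon=0$, and at $\epsilon=0$ its generating function is homogeneous of degree one. Near $\phi=\pi$ we use the symplectic coordinates $K$, $\theta'=\theta+\beta(\phi-\pi)$ and $z=(y,\phi-\pi)$. Generating functions constructed there are extended by a cutoff in $\phi$. Throughout, $\bar H$ is the mean of the current Hamiltonian over $\theta$, and $R$ is the rest.

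First, let $\epsilon=0$. Since $\mu_1\ne0$ and $U''(\pi)\ne0$, Poincaré's continuation theorem [15] extends the periodic orbits $z=0$ smoothly in $b$. They fill a symplectic cylinder, which we parametrize by the action $K$ and a uniformly rotating angle. A Hamiltonian isotopy carries this parametrized cylinder back to $z=0$. The Hamiltonian becomes $K^{4/3}e_c+Q+O(|z|^3)$, with $Q$ quadratic in $z$.

Second, at $b=0$ we have $Q=\mu_1y^2/2$, so the monodromy matrix is unipotent. For small $b$ it has a real logarithm that is smooth in $b$. The Floquet transformation then makes $Q$ independent of $\theta'$. The time dependence of these two changes adds terms $O(\epsilon)$.

Third, give $z$ weight $1$ and $\epsilon$ weight $3$, so that $R$ has weight $k\ge3$. To remove its leading term we must invert
$$\tfrac43K^{1/3}e_c\,\partial_{\theta'}+\{\cdot,Q\}$$
on polynomials in $z$ of degree at most $k$ whose coefficients have zero mean. The second summand is nilpotent at $b=0$, so this is possible for $b\le b_*(k)$. A Poisson bracket lowers the total weight by at most two, and $\epsilon\partial_t$ raises it. Hence the new $R$ has weight at least $k+1$. We continue until the weight is $2M$.

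Fourth, give $y$, $b$, $\epsilon$ weights $1$, $2$, $3$, so that $R$ has weight $k\ge2$. Use the generating function $W$ of zero mean with $\partial_KH_0\,\partial_\theta W=R$. The new $R$ comes from $\partial_PH_0\,\partial_\phi W$, from $\epsilon\partial_tW$, and from brackets of $W$ with terms of weight at least two. Now a bracket lowers the weight by at most one and $\partial_t$ by at most two, so the new $R$ has weight at least $k+1$. Each such step costs at most one unit of the weight gained in the third change. After $M$ steps both weights are at least $M$, which proves (iii).

At $\epsilon=0$ the last two changes alter the Hamiltonian by $O(|z|^3)$, which gives (ii). The term of first order in $b$ has the form $F+\{H_0,W_1\}$, and the mean of the bracket is a multiple of $\partial_PH_0=O(y)$. This gives (i). ∎

***The averaged system is a pendulum with twist.*** For fixed $K$ and $t$, regard $\bar H$ as a Hamiltonian on the cylinder $(P,\phi)$. Let $4\pi J$ be the area of the region where $\bar H$ is below its value $h$ at the given point. Put $\delta=(b+r^2)^{1/2}$ and $Y=y/\delta$. By (i), up to an additive constant,
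$$
\delta^{-2}\bar H=\tfrac12\mu_1Y^2+\frac{b}{\delta^2}\,\mu_2U(\phi)+O(\delta),\tag{5}
$$
with $\mu_1,\mu_2$ evaluated at $y=0$. The estimate holds with all derivatives in $(Y,\phi,K)$ for bounded $Y$.

At $b=0$ this gives $J^2=y^2+O(r^3)$ for $|y|\le Cr$. In general, $J\le3r$ implies $|y|\le C\delta$. If also $b\ge r^{2/3}$, the point lies in the well and $|z|\le C(r/\delta)^{1/2}\le Cr^{1/3}$. In either case $\varrho\le Cr^{1/3}$. So, by taking $M$ large, we can arrange that
$$
\|R\|_{C^\ell}\le r^{2M'}\quad\text{on }\{J\le3r\},\tag{6}
$$
for any prescribed $\ell$ and $M'\ge L$.

The level curves in $\{r/2\le J\le3r\}$ are librations, rotations in either direction, or the separatrix $h=h_s$. By (5), rotations occur only for $b\le Cr^2$, and the separatrix only for $b\asymp r^2$. Let $\mathcal T$ be the period of a closed level curve, and let $\mathcal J=(2\pi)^{-1}\oint P\,d\phi$ be its action, oriented along the motion. Then
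$$
\mathcal J=2J\ \text{ for librations},\qquad \mathcal J=J\pm\beta K+O(r^2)\ \text{ for rotations}.\tag{7}
$$
The second formula holds because, by (5), the two rotational curves of one level are symmetric in $y$ up to $O(\delta^2)$.

**Lemma 2.** *Let $d\le r^3$. On the level curves in $\{r/2\le J\le3r\}$ whose energy is at distance at least $d$ from the separatrix,*
$$c\le\delta\,\mathcal T\le C\ln(1/d),\qquad |\partial_h\mathcal T|\ge c\,\mathcal T/\delta^2 .$$
*The action-angle transformation of $\bar H$ and its inverse have $C^k$ norms at most $d^{-C_k}$, in all variables including $K$ and $t$. The exponents $C_k$ do not depend on $M$. All this holds also for $\epsilon=0$.*

*Proof.* Drop the error in (5). The period of rotations then has a nonzero derivative in the energy.

For librations, the restoring force $f(\xi)=-U'(\pi-\xi)$ satisfies $f''\le-\frac45\sin\xi$ by (4). Hence
$$(f/\xi)'=\xi^{-2}\int_0^\xi xf''(x)\,dx\le-c\,\xi .$$
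The period at amplitude $a$ is proportional to
$$\int_0^1\Big(\int_x^1a^{-1}f(ax')\,dx'\Big)^{-1/2}dx,$$
so its derivative in $a$ is at least $ca$. Its derivative in the energy is therefore positive, including at the center.

Near the level of a nondegenerate saddle, the period has the standard form $a_1\ln(1/|h-h_s|)+a_2$, with smooth coefficients and $a_1>0$. These properties are uniform over our compact family of pendula and persist under small smooth perturbations. Rescaling gives the first two estimates.

The angles are obtained by following the flow for at most one period. In the scaled variables this takes time $O(\ln(1/d))$, so the variational equations give bounds polynomial in $1/d$. Undoing the scaling, and the small size of the curves near the center, cost only powers of $r$. The exponents are determined by the Lipschitz constants and saddle exponents of the unperturbed pendula, so they do not depend on $M$. ∎

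***Invariant tori keep $K$ constant for arbitrarily slow driving.*** Let $\mathcal A=\{r\le J\le2r\}$. A transport lasts a fast time of order $1/\epsilon$, so (6) alone is useless when $\epsilon$ is very small. We overcome this by constructing an exact integral of the frozen system.

We use the KAM theorem with parameters of Popov and Topalov [16, Sec. 10], in the following weakened form. There are constants $\ell$, $\nu_0$, $C$ with this property. Let $\gamma,\rho\in(0,1)$. Let $\mathcal P(\vartheta,x;\omega,t)$ be smooth for $\vartheta\in\mathbb T^2$, $|x|<\rho$, $\omega$ in a disc and $t$ in an interval. Suppose that the $C^\ell$ norm of $\mathcal P(\vartheta,\rho x;\omega,t)$ is at most $\nu\gamma\rho$, with $\nu\le\nu_0$. Then there are maps $\Psi(\vartheta,\omega,t)$ and $\tilde\omega(\omega,t)$, within $C\nu/\gamma$ of $(\vartheta,0)$ and $\omega$ in $C^1$, such that $\Psi(\mathbb T^2,\omega,t)$ is an invariant torus of $\tilde\omega\cdot x+\mathcal P(\cdot,\cdot;\tilde\omega,t)$ whenever $\omega$ is at distance at least $\gamma$ from the boundary and $|k\cdot\omega|\ge\gamma|k|^{-2}$ for all integer $k\ne0$.

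**Lemma 3.** *Outside a set of initial conditions of volume $r^L$, the variable $K$ changes by $O(r^L)$ on every time interval that the orbit spends in $\mathcal A$.*

*Proof.* If $\epsilon\ge r^{M'}$, then $|dK/dt|\le r^{M'}$ by (6). So let $\epsilon<r^{M'}$. Then $\mathcal H=H_*+R_1$, with $\|R_1\|_{C^\ell}=O(r^{M'})$.

Put $d=r^{3L}$ and $e=H_*/K^{4/3}$. Let $e_s(t)$ be the value of $e$ at the saddle. It is smooth down to $b=0$, because $\partial_\phi H_*$ is divisible by $b$. Away from the layer $|e-e_s|<d/4$, we treat the librations and the two families of rotations separately.

In each family $H_*$ has actions $(K,\mathcal J)$ and frequencies $\omega_1\asymp1$ and $\omega_2=2\pi/\mathcal T$. By homogeneity $\mathcal J=Kj(e,t)$, and the ratio $v=\omega_2/\omega_1\in(0,1)$ depends only on $e$ and $t$. Since $1/v=-\partial_K\mathcal J|_{h}=\frac43e\,\partial_ej-j$, we have, at $K=1$,
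$$\partial_e(1/v)=\frac{\mathcal T+4e\,\partial_h\mathcal T}{6\pi}.$$
By Lemma 2 the second term dominates for small $\delta$. Thus $v$ is monotone in $e$, and we can write $e=\mathcal E(v,t)$. Together with homogeneity, this shows that the frequency map has an inverse $\mathcal I(\omega,t)$. Both $\mathcal E$ and $\mathcal I$ have $C^k$ norms polynomial in $1/d$.

Let $\gamma$ be a high power of $d$, fixed below. Let $\mathcal C$ be the set of $v\in[0,1]$ with $|k_1+k_2v|\ge\gamma|k|^{-2}$ for all integer $k\neq0$. Its complement in $[0,1]$ has measure $O(\gamma)$.

Apply the KAM theorem, with Diophantine constant $c\gamma$ and $\rho=r^{M'/2}$, to
$$\mathcal P=H_*(\mathcal I+x)-H_*(\mathcal I)-\omega\cdot x+R_1 .$$
We extend $\mathcal P$ to a fixed domain of $(\omega,t)$ by a cutoff, which costs a power of $d$. Then $\nu\le d^{-C}\rho/\gamma$, which is as small a power of $r$ as we wish if $M'$ is large.

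The resulting parametrization of phase space by $(\vartheta,\omega)$ is $C^1$-close to the unperturbed one, also in $t$, and so it is invertible. Let $\hat v$ be the function $\omega_2/\omega_1$ in these coordinates. On $\mathcal A\cap\{|e-e_s|\ge d/2\}$ we obtain
$$\|\hat v-v\|_{C^1}\le\gamma,\qquad \{\hat v,\mathcal H\}=0\ \text{ wherever }\hat v\in\mathcal C .$$

Now put $\Gamma(v)=\operatorname{mes}(\mathcal C\cap[0,v])=v+O(\gamma)$ and $\hat e=\mathcal E(\Gamma(\hat v),t)$. Since $\Gamma'=1_{\mathcal C}$, the Poisson bracket drops out of the derivative of $\hat e$ along a true orbit. For almost every $t$,
$$\frac{d\hat e}{dt}=\mathcal E_v\,1_{\mathcal C}(\hat v)\,\partial_t\hat v+\mathcal E_t .$$
Comparison with $\partial_te=\mathcal E_v\,\partial_tv+\mathcal E_t$ gives
$$|\hat e-e|\le d^{-C}\gamma,\qquad \Big|\frac{d\hat e}{dt}-\partial_te\Big|\le d^{-C}\big(\gamma+1_{\{\hat v\notin\mathcal C\}}\big).$$
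The exponents here do not depend on $\gamma$, and the set $\{\hat v\notin\mathcal C\}$ has volume at most $d^{-C}\gamma$. We choose $\gamma$ so that $d^{-C}\gamma$ and $d^{-C}\operatorname{vol}\{\hat v\notin\mathcal C\}$ are at most $d^2$.

To join the three families, let $\tilde e$ be the point of $[\hat e-d,\hat e+d]$ closest to $e_s$, and put $\tilde e=e_s$ where $|e-e_s|\le d/2$. This is a Lipschitz function on all of $\mathcal A$. The function
$$\tilde K=(\mathcal H/\tilde e)^{3/4}$$
differs from $K$ by $O(d)$. Along an orbit, $d\ln\mathcal H/dt=\partial_te/e+O(d)$, and hence
$$
\Big|\frac{d\tilde K}{dt}\Big|\le\Phi:=Cd+C\,1_{\{|e-e_s|\le2d\}}+d^{-C}1_{\{\hat v\notin\mathcal C\}} .
$$

Set $\Phi=0$ outside $\mathcal A$. By Lemma 2 the layer has volume $O(d\,r^{-1}\ln(1/d))$. So the integral of $\Phi$ over phase space and over the duration of the transport is at most $d^{2/3}$. By Liouville's theorem and Markov's inequality, the integral of $\Phi$ along the orbit is at most $d^{1/3}=r^L$ outside a set of initial conditions of volume $d^{1/3}$. ∎

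***Few orbits linger near the saddle.*** Fix a small $\phi_0>0$ and put $\Delta=C_N\,\epsilon\, r^{-1}\ln(1/r)$, with $C_N$ large. For small $r$ we have $\Delta\le r^4$. At times when $b\asymp r^2$, let $\Sigma_t$ be the set of points whose orbits stay in $\mathcal A\cap\{|\phi|\le\phi_0\}$ throughout $[t-\Delta,t+\Delta]$.

**Lemma 4.** *Outside a set of initial conditions of volume $r^{N+1}$, an orbit spends a total time at most $r^4$ in the sets $\Sigma_t$.*

*Proof.* Take two points of $\Sigma_t$ with the same $K$. Use the variables $(\phi,y/r)$ and the time $rs$, in which the window has half-length $C_N\ln(1/r)$. On this window $\alpha$ is constant, $b/r^2$ is constant up to $O(r^2)$, and $K$ changes by $O(r^{L-2})$, by (6).

By (5) and the mean value theorem, the difference of the two solutions satisfies a linear system with forcing $O(r^{L-4})$. For small $\phi_0$, its matrix is uniformly close to the constant hyperbolic matrix
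$$\begin{pmatrix}0&\mu_1\\-br^{-2}\mu_2U''(0)&0\end{pmatrix}.$$
The system therefore has an exponential dichotomy. Since the difference is bounded on the whole window, its size at the midpoint is at most $C(r^{cC_N}+r^{L-4})\le r^{N+5}$.

Thus $\operatorname{vol}\Sigma_t\le Cr^{2N+10}$. Liouville's theorem and Markov's inequality finish the proof. ∎

***The action survives capture and release.*** We now prove the Proposition for every orbit outside the exceptional sets of Lemmas 3 and 4.

*Control of $K$.* As long as $J\le2r$, we have $\mathcal H=K^{4/3}e_c+O(r^{2/3})$. If $b\ge r^{2/3}$, then $|z|\le Cr^{1/3}$, and Lemma 1(ii) gives $\partial_t\mathcal H=K^{4/3}\dot e_c+O(r^{1/3})$. If $b\le r^{2/3}$, then $\alpha$ is constant, and both $\partial_t\mathcal H$ and $\dot e_c$ are $O(|\dot b|+r)$. Hence
$$\Big|\frac{d}{dt}\ln\frac{\mathcal H}{e_c}\Big|\le Cr^{1/3}+C|\dot b|\,1_{\{b\le r^{2/3}\}} .$$
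As $b$ is monotone in each stage, $K$ changes by $O(r^{1/3})$. In particular it stays in the enlarged interval.

At both ends of the transport, $b=0$, the change of variables is $O(\epsilon)$, and $J^2=y^2+O(r^3)$. It therefore suffices to show that $J$ never reaches $(1+\eta/2)r$.

Suppose that it does. Then there is an interval $[t_1,t_2]$, spent in $\mathcal A$, on which $J$ increases by $\eta r/4$. We show that in fact it changes by $o(r)$.

Freeze $K$ at $K(t_1)$ in $\bar H$. Write $\zeta=(P,\phi)$, and let $h(t)$ be the value of $\mathcal H$ along the orbit. Lemma 3 and (6) give
$$
\frac{d\zeta}{ds}=X_{\bar H}(\zeta)+O(r^L),\qquad h=\bar H(\zeta,t)+O(r^L),\qquad \frac{dh}{dt}=\partial_t\bar H(\zeta,t)+O(r^L),\tag{8}
$$
where $X_{\bar H}$ is the Hamiltonian vector field. Freezing $K$ alters $J$ by $o(r)$.

The orbit can satisfy $|h-h_s|\le r^3$ only when $b\asymp r^2$, that is, while the coupling is being switched on or off. In each of these two stages, take the first and the last such time in $[t_1,t_2]$. They bound a *crossing interval*. What remains of $[t_1,t_2]$ consists of at most three *regular intervals*.

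*Regular intervals.* The function $\partial_t[\mathcal J(\bar H(\zeta,t),t)]$ has zero time average on each closed level curve; this is the identity behind the classical adiabatic theorem [15]. So it equals $\{g,\bar H\}$ for a smooth function $g$. Lemma 2, with $d=r^3/2$, bounds $g$, $\mathcal J$ and their first two derivatives by a fixed power of $1/r$. By (8),
$$\frac{d}{dt}\big[\mathcal J(h(t),t)-\epsilon g(\zeta(t),t)\big]=O\big(r^{-A_0}(\epsilon+r^L)\big),\qquad |g|\le r^{-A_0},$$
where $A_0$ does not depend on $M$. We set $A=\max(6,A_0+2)$. Then $\mathcal J$ changes by $O(r^2)$. By (7) so does $J$, because $\beta$ is constant while the orbit rotates.

*Crossing intervals.* Let $[t',t'']$ be such an interval, and put $D=|b(t'')-b(t')|$. On it $\alpha$ is constant, $b\asymp r^2$, and $\dot b$ does not change sign. Write $V(\phi)=U(0)-U(\phi)\ge0$. By (8) and Lemma 1(i),
$$\frac{d}{dt}(h-h_s)=-\dot b\,\big[\mu_2V(\phi)+O(r)\big]+O(r^4).$$
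Since $|h-h_s|\le r^3$ at both ends,
$$\int_{t'}^{t''}|\dot b|\,V\,dt\le C(rD+r^3).\tag{9}$$

To bound this integral from below, take $t\in[t'+\Delta,t''-\Delta]$ at which the orbit is not in $\Sigma_t$. Then $|\phi|>\phi_0$ somewhere in the window $[t-\Delta,t+\Delta]$. Since $|d\phi/ds|\le Cr$, we have $|\phi|\ge\phi_0/2$ during a fast time of at least $c/r$ inside the window. So the mean of $V$ over the window is at least $c/\ln(1/r)$.

Multiply this bound by $|\dot b(t)|$ and integrate in $t$. The times excluded by Lemma 4, the two ends of the interval, and the variation of $\dot b$ across a window each contribute $O(r^4)$. We obtain
$$\int_{t'}^{t''}|\dot b|\,V\,dt\ge\frac{cD}{\ln(1/r)}-Cr^4 .$$
With (9), this gives $D\le Cr^3\ln(1/r)=o(r^2)$.

By (5), whenever $|h-h_s|\le r^3$ we have $J=\chi\sqrt b+o(r)$, where $\chi$ depends only on the frozen $K$ and on $\alpha$. Hence $J$ changes by $o(r)$ across the interval. Summing over the at most five intervals gives the required contradiction, and proves the Proposition. ∎

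We close by relating the result to the entropy argument of Ref. [8]. The ideal cycle stretches the resonant cone by $\lambda$ along its axis and narrows its angle by $\lambda^2$. This corresponds to the entropy increment $2\ln\lambda=\frac32\ln\Lambda$ of that argument. There the narrowed cell is spread out again by mixing. Here it stays inside the original cone, and this is what permits control for all time. The density that we obtain is positive but small. Whether almost every high-energy orbit of (1) accelerates, and whether the particular cycle simulated in Ref. [8] produces a geometric Brownian motion, remain open.

## References

[1] E. Fermi, Phys. Rev. **75**, 1169 (1949).

[2] S. Ulam, in *Proc. Fourth Berkeley Symposium on Mathematical Statistics and Probability*, Vol. 3, p. 315 (1961).

[3] R. Dieckerhoff and E. Zehnder, Ann. Scuola Norm. Sup. Pisa **14**, 79 (1987); S. Laederich and M. Levi, Ergodic Theory Dynam. Systems **11**, 365 (1991).

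[4] X. Yuan, L. Chen and J. Li, arXiv:2104.05898.

[5] V. Gelfreich and D. Turaev, Commun. Math. Phys. **283**, 769 (2008).

[6] V. Gelfreich, V. Rom-Kedar, K. Shah and D. Turaev, Phys. Rev. Lett. **106**, 074101 (2011); V. Gelfreich, V. Rom-Kedar and D. Turaev, arXiv:1305.2624; B. Batistić, arXiv:1404.1747.

[7] J. Zhou, arXiv:1907.11756; D. Karagulyan and J. Zhou, arXiv:2110.11530.

[8] T. Pereira and D. Turaev, *Exponential energy growth in adiabatically changing Hamiltonian systems*, arXiv:1410.1722; see also Math. Model. Nat. Phenom. **10**(3), 31 (2015).

[9] H. Yoshida, Physica D **29**, 128 (1987).

[10] V. I. Veksler, J. Phys. USSR **9**, 153 (1945); E. M. McMillan, Phys. Rev. **68**, 143 (1945).

[11] A. I. Neishtadt, J. Appl. Math. Mech. **39**, 594 (1975); J. Henrard, Celest. Mech. **27**, 3 (1982).

[12] D. V. Anosov, Izv. Akad. Nauk SSSR Ser. Mat. **24**, 721 (1960); T. Kasuga, Proc. Japan Acad. **37**, 366 (1961).

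[13] J. Pöschel, Comm. Pure Appl. Math. **35**, 653 (1982); L. Chierchia and G. Gallavotti, Nuovo Cimento B **67**, 277 (1982).

[14] NIST Digital Library of Mathematical Functions, §22.11.

[15] V. I. Arnold, V. V. Kozlov and A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed. (Springer, 2006).

[16] G. Popov and P. Topalov, *From KAM tori to isospectral invariants and spectral rigidity of billiard tables*, arXiv:1602.03155.
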